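\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\PSL}{\mathrm{PSL}_2(\mathbb{R})}
\newcommand{\SL}{\mathrm{SL}_2(\mathbb{R})}
\newcommand{\mcg}{\operatorname{Mod}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cI}{\mathcal{I}}

\title[Orbit closures in genus two]{Orbit closures and invariant measures for the mapping class group on $\PSL$-characters in genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all orbit closures and all locally finite ergodic measures for the mapping class group on the non-elementary $\PSL$-characters of even Euler class in genus two. A representation with dense image has a dense orbit in its component, which proves a conjecture of March\'e and Wolff. We then show that this principle, which was expected for all closed surfaces, fails in odd Euler class: an explicit representation with squared traces in $\Z[\sqrt2]$ has dense image and a closed, discrete orbit.
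\end{abstract}

\maketitle

\section{Introduction and statements}

\subsection{From almost every orbit to every orbit}

Let $\Sigma$ be the closed oriented surface of genus two, and $\Gamma$ its fundamental group. The conjugacy classes of non-elementary representations $\Gamma\to\PSL$ form a symplectic manifold $X$ of dimension six. Its volume $\nu$ is preserved by the mapping class group $\mcg(\Sigma)$. Besides two copies of Teichm\"uller space, $X$ has two components $X_{\pm1}$ of Euler class $\pm1$ and two components $X_0^\pm$ of Euler class zero. J.~March\'e and M.~Wolff \cite{MW1,MW2} proved that the action is ergodic on each of these four.

Ergodicity says nothing about the orbit of a given representation. The image of such a representation is either discrete or dense, and in the first case the orbit is closed. March\'e and Wolff conjectured that every other orbit in $X_0^+$ is dense \cite[Section 3.3]{MW2}. This is an instance of a general expectation for closed surfaces, recorded for example in \cite{BF}: a dense image should force a dense orbit.

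\subsection{Euler class zero}

We prove the conjecture, together with its analogue for $X_0^-$. An elliptic element of infinite order will be called an \emph{irrational rotation}.

\begin{theorem}\label{ThmOrbits}
For $[\rho]\in X_0^+\cup X_0^-$, the following are equivalent.
\begin{enumerate}
\item The image of $\rho$ is dense in $\PSL$.
\item Some simple closed curve is mapped to an irrational rotation.
\item The orbit of $[\rho]$ is dense in its component.
\end{enumerate}
When these conditions fail, the orbit is closed and discrete, and $\rho$ factors through the fundamental group of a handlebody bounded by $\Sigma$.
\end{theorem}

\begin{theorem}\label{ThmMeasures}
Up to a scalar, the locally finite ergodic $\mcg(\Sigma)$-invariant Borel measures on $X_0^+\cup X_0^-$ are the restrictions of $\nu$ to the two components, and the counting measures on the orbits of representations with discrete image.
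\end{theorem}

As the action on Teichm\"uller space is proper, this settles both classification problems for all non-elementary representations which lift to $\SL$.

\subsection{Odd Euler class}

In the two remaining components the expected statement is false.

\begin{theorem}\label{ThmExample}
Each of $X_1$ and $X_{-1}$ contains a representation $\rho$ with dense image whose orbit is closed and discrete. Moreover, $\tr^2\rho(\gamma)$ is an integer for every simple closed curve $\gamma$.
\end{theorem}

These components therefore carry a locally finite invariant measure which is singular with respect to $\nu$ and is concentrated on dense representations. G.~Faraco asks when the orbit of a non-discrete representation accumulates on a discrete one \cite[Question 1.1]{Far}. In genus two, we see that this always happens in Euler class zero and can fail in Euler class $\pm1$.

We do not obtain a full classification in $X_{\pm1}$. We show that an orbit there is dense as soon as a non-separating simple curve is mapped to an irrational rotation, but we do not know whether all the other orbits are closed. We also leave open the classification in higher genus.

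\subsection{Earlier work}

For $\mathrm{SU}(2)$ and surfaces of positive genus, J.~Previte and E.~Xia \cite{PX1} proved that a dense image forces a dense orbit. They found exceptions on the four-holed sphere, some of them in $\SL$ \cite{PX2}. On the compact Deroin--Tholozan components of punctured spheres, orbit closures and invariant measures are studied in \cite{BFM,BM}. For closed surfaces and $\PSL$, ergodicity in higher genus has recently been obtained by Y.~Lin \cite{Lin} in Euler class zero and by X.~Wan \cite{Wan} for small non-zero Euler classes. These results concern almost every orbit.

We know of no earlier example like that of Theorem~\ref{ThmExample} for a closed surface and a simple Lie group. It is reminiscent of the exceptions attached to real quadratic fields for periods of abelian differentials in genus two \cite{CDF}.

\subsection{Brief outline of the proofs}

A representation of Euler class zero is given by six involutions of $\HH$ with trivial product: half-turns in $X_0^+$, reflections in $X_0^-$. Suppose that no simple curve is mapped to an irrational rotation. Then only finitely many angles occur on simple curves, and we may choose three of the involutions whose determinant cannot be decreased. This choice forces the sextuple to consist of these three involutions, each taken twice, and the group they generate to be discrete.

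If on the contrary there is one irrational rotation, Dehn twisting along it produces enough others for their twist flows to span the tangent space. This gives both the density of the orbit and the uniqueness of the measure.

The example comes from the hyperelliptic involution $\iota$, which is central in $\mcg(\Sigma)$ but acts non-trivially on traces in odd Euler class. We arrange for $\rho\circ\iota$ to be the Galois conjugate of $\rho$.

\subsection{Organisation of the article}

Section~\ref{SecSextuples} sets up the notation. Sections~\ref{SecPoints} and~\ref{SecLines} prove the discreteness criterion for half-turns and for reflections. Theorems~\ref{ThmOrbits} and~\ref{ThmMeasures} are proved in Section~\ref{SecDynamics}. Theorem~\ref{ThmExample} is proved in Section~\ref{SecExample}, which depends only on Section~\ref{SecSextuples}.

\section{Sextuples of involutions}\label{SecSextuples}

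\subsection{Sextuples and representations}

We regard $\Gamma$ as the subgroup of even words in
\[\Gamma_o=\langle c_1,\dots,c_6\mid c_i^2=1,\ c_1\cdots c_6=1\rangle,\]
with standard generators $a_1=c_1c_2$, $b_1=c_3c_2$, $a_2=c_4c_5$, $b_2=c_6c_5$. Conjugation by any odd word represents $\iota$.

A \emph{leapfrog move} on a sequence of involutions replaces two consecutive terms $(s,s')$ by $(s',s'ss')$. Two sequences are \emph{equivalent} if they are related by such moves and their inverses. They then have the same product and generate the same group.

The \emph{double} of a triple $(s_1,s_2,s_3)$ is $(s_1,s_1,s_2,s_2,s_3,s_3)$. Two equal consecutive terms can be moved past any other term without changing anything, so the double is equivalent to $(s_1,s_2,s_3,s_3,s_2,s_1)$. It follows that equivalent triples have equivalent doubles. A sextuple is \emph{pinched} if it is equivalent to a double.

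We use the following results; see Theorems 1.1 and 1.4, Proposition 2.1 and Section 3.3 of \cite{MW2}.

\begin{theorem}[March\'e--Wolff]\label{ThmMW}
\leavevmode
\begin{enumerate}
\item The action of $\mcg(\Sigma)$ is ergodic on each of $X_0^\pm$ and $X_{\pm1}$.
\item A representation in $X_0^+$ (resp.\ $X_0^-$) extends to $\Gamma_o$, the $c_i$ being mapped to half-turns (resp.\ reflections). The mapping class group acts on these sextuples by leapfrog moves.
\item A sextuple of $X_0^+$ which is not pinched is equivalent to sextuples whose six centres lie in arbitrarily small discs.
\end{enumerate}
\end{theorem}

The extension in (2) depends analytically on $\rho$, since the image of $c_i$ is the unique isometry conjugating $\rho$ to $\rho(c_i\,\cdot\,c_i)$. We denote the sextuple by $z$ and the group it generates by $\Lambda$. This group contains $\rho(\Gamma)$ with index at most two. Being finitely generated and linear, it is virtually torsion-free, so \emph{the orders of its torsion elements are bounded}.

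\subsection{Pairs and triples}

A \emph{pair} (resp.\ \emph{triple}) \emph{of $z$} is a subsequence of length two (resp.\ three) of a sextuple equivalent to $z$. Leapfrog moves can bring any subsequence to the front or to the back without changing its terms. Hence the product of a pair is the image of a non-separating simple curve, and the square of the product of a triple is the image of a separating one. A triple equivalent to a triple of $z$ is again a triple of $z$.

We identify a half-turn with its centre, seen as a vector $(h,\beta)\in\R\times\C$ with $h>0$, of norm one for the form $h^2-|\beta|^2$. Its matrix in $\mathrm{SU}(1,1)\simeq\SL$ is
\[S(h,\beta)=\begin{pmatrix} ih&\beta\\ \bar\beta&-ih\end{pmatrix}.\]
We identify a reflection with its line, and with a vector of norm one for the opposite form, defined up to sign. In both cases $\langle\cdot,\cdot\rangle$ denotes the relevant form, and a leapfrog move reads $(v,w)\mapsto(w,2\langle v,w\rangle w-v)$.

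The \emph{invariant} of a triple is $\Delta=|\det(v_1,v_2,v_3)|$. Equivalent triples have the same invariant. For half-turns, $2\Delta$ is the absolute value of the trace of the product, and
\[\Delta=\sinh d(v_1,v_2)\,\sinh d\bigl(v_3,(v_1v_2)\bigr).\]
The \emph{cosines} $k_1,k_2,k_3$ of the triple are the three numbers $\langle v_i,v_j\rangle$, $i<j$. The Gram determinant gives
\begin{equation}\label{Gram}
1-k_1^2-k_2^2-k_3^2+2k_1k_2k_3=\begin{cases}\Delta^2&\text{for half-turns,}\\-\Delta^2&\text{for reflections.}\end{cases}
\end{equation}
Any chosen cosine, say $k_3$, can be replaced by $2k_1k_2-k_3$ through one move or its inverse, the other two being kept.

The half-turns about the points of a line, and the reflections in the lines of a pencil, form families $s(t)$ indexed by $\R$ or $\R/\pi\Z$, such that $s(t)s(t')s(t'')=s(t-t'+t'')$. After a change of origin, a triple in such a family is of the form $(s(t),s(t+t'),s(t'))$.

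\begin{lemma}\label{Euclid}
If $\Z t+\Z t'$ is cyclic and $t_0$ is any generator, this triple is equivalent to $(s(t_0),s(t_0),s(0))$ and to $(s(0),s(t_0),s(t_0))$. If $\Z t+\Z t'$ is dense in $\R$, there are equivalent triples with $t'$ non-zero and arbitrarily small.
\end{lemma}

\begin{proof}
The two moves send $(t,t')$ to $(t+t',t')$ and to $(t,t'-t)$. They generate $\mathrm{SL}_2(\Z)$, which is transitive on the generating pairs of a cyclic group. The second statement is Euclid's algorithm.
\end{proof}

\subsection{Closed orbits}\label{SubsecClosed}

The elements $g_i=c_ic_{i+1}$, $1\le i\le4$, generate $\Gamma$. Near a point of $X$, lift their images continuously to $\SL$. The traces of the products $g_{i_1}\cdots g_{i_m}$ with $i_1<\dots<i_m$ generate the ring of trace functions \cite{CS}, and so define a local embedding of $X$. This has the following consequence.

\begin{lemma}\label{Closed}
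Suppose that for every convergent sequence $[\rho_n]$ in an orbit and every $\gamma\in\Gamma$, the sequence $\tr^2\rho_n(\gamma)$ is eventually constant. Then the orbit is closed and discrete.
\end{lemma}

The lemma applies whenever the image is discrete, because the squared traces of a finitely generated Fuchsian group form a closed discrete subset of $\R$.

\section{Reduction of six points}\label{SecPoints}

\begin{proposition}\label{PropPoints}
Let $z$ be a sextuple of $X_0^+$. If no triple of $z$ has an irrational rotation as its product, then $z$ is pinched and $\Lambda$ is discrete.
\end{proposition}

\subsection{Hourglasses}\label{SubsecHourglass}

Borrowing a word from \cite{MW2}, we call $z=(x_1,x_2,x_3,y_3,y_2,y_1)$ an \emph{hourglass} if the invariant $\Delta$ of $(x_1,x_2,x_3)$ lies in $(0,1)$. The triples $(x_1,x_2,x_3)$ and $(y_1,y_2,y_3)$ then have the same product, a rotation $R$. After conjugating by an isometry, possibly reversing the orientation, we have
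\[R=\pm\operatorname{diag}(e^{i\phi},e^{-i\phi}),\qquad 0<\phi<\tfrac\pi2,\qquad \Delta=\cos\phi .\]
Let $\cP$ (resp.\ $\cQ$) be the set of points occurring in triples equivalent to $(x_1,x_2,x_3)$ (resp.\ $(y_1,y_2,y_3)$). A triple is equivalent to its conjugate by its own product, so both sets are $R$-invariant.

Given points $x$ and $y$, let $u$ and $v$ be their distances to the centre of $R$, and $\psi$ the angle from $x$ to $y$ at this centre. Set
\begin{align}
B(x,y)&=\cosh u\cosh v-\sinh u\sinh v\,\frac{\cos(\phi-\psi)}{\cos\phi}\label{DefB}\\
&=\langle x,y\rangle-\tan\phi\,\sinh u\sinh v\sin\psi .\notag
\end{align}
This is a bilinear form, with $B(x,x)=1$ and $B(y,x)=B(x,Ry)$. Its role is modelled on that of the Euler form in the theory of exceptional bundles \cite{DLP}.

Every $x\in\cP$ is the last term of a triple $(w_0,w_1,x)$ equivalent to $(x_1,x_2,x_3)$. Denoting by $s_x$ the half-turn about $x$, we have $s_{w_0}s_{w_1}=Rs_x$. The traces of $Rs_x$ and $Rs_xs_y$ give
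\begin{equation}\label{Traces}
k(x):=\langle w_0,w_1\rangle=\cosh u\sin\phi,\qquad |\det(w_0,w_1,y)|=\Delta\,|B(x,y)| .
\end{equation}
If $y\in\cQ$, then $(w_0,w_1,y)$ is a triple of $z$, of invariant $\Delta|B(x,y)|$. We define $k$ on $\cQ$ in the same way, and call a point \emph{small} if $k-1<\Delta/\sqrt3$.

\begin{lemma}\label{Small}
Both $\cP$ and $\cQ$ contain small points. If $x$ and $y$ are small, then $B(x,y)>-1$.
\end{lemma}

\begin{proof}
Consider the vectors of cosines of the triples equivalent to $(x_1,x_2,x_3)$. In their closure, choose one of least sum, ordered so that $1\le k_1\le k_2\le k_3$. Minimality gives $k_3\le k_1k_2$. In this range the left side of \eqref{Gram} increases with $k_3$, hence
\[\Delta^2\ge 1-k_1^2+2k_2^2(k_1-1)\ge(k_1-1)^2(2k_1+1).\]
So $k_1-1<\Delta/\sqrt3$. Every cosine of an equivalent triple is a value of $k$ on $\cP$, so $\cP$ contains a small point. The same goes for $\cQ$.

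For a small point, \eqref{Traces} gives
\[\sinh^2u\,\Bigl(\frac1\Delta-1\Bigr)=\frac{k^2-1+\Delta^2}{\Delta(1+\Delta)}<\frac43 .\]
Therefore $B(x,y)\ge\cosh(u-v)-\sinh u\sinh v\,(1/\Delta-1)>-1/3$.
\end{proof}

\subsection{Finding a smaller triple}

\begin{lemma}\label{Smaller}
In every hourglass there are $x\in\cP$ and $y\in\cQ$ with $|B(x,y)|<1$.
\end{lemma}

\begin{proof}
Suppose not. Since $B(y,x)=B(x,Ry)$, this assumption is symmetric in $\cP$ and $\cQ$. Choose small points $x\in\cP$ and $y\in\cQ$, say with $v\le u$. Applying a power of $R$ to $y$, we may assume that $|\psi|\le\phi$. By Lemma~\ref{Small}, the numbers $t=B(x,y)$ and $t'=B(y,x)$ are both at least $1$. Put $k=k(x)$ and $m=\langle x,y\rangle-1$, so that $t+t'=2(1+m)$. We first show that
\begin{equation}\label{Product}
tt'<2k-1 .
\end{equation}

The inequalities $t,t'\ge1$ mean that $\sinh u\sinh v\,|\sin\psi|\le m\cot\phi$. Since $1-\cos\psi\le|\sin\psi|\tan\frac\phi2$ and $\cot\phi\tan\frac\phi2=\frac\Delta{1+\Delta}$, we get
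\[m=\cosh(u-v)-1+\sinh u\sinh v\,(1-\cos\psi)\le\cosh(u-v)-1+\frac{\Delta}{1+\Delta}\,m .\]
Define $u_0>0$ by $\cosh u_0\sin\phi=1$, so that $\tanh u_0=\Delta$. As $k(y)>1$, we have $u_0<v\le u$. With $\delta=u-u_0$ and $\kappa=\cosh\delta-1$, this gives
\[m\le(1+\Delta)\kappa,\qquad k-1=\kappa+\Delta\sinh\delta .\]
Hence $k-1-m\ge\Delta(1-e^{-\delta})>0$. Since $x$ is small, we have $m<\Delta$ and $\sinh\delta<1$. Thus $e^\delta<3$ and $\kappa=\frac12(e^\delta-1)(1-e^{-\delta})<1-e^{-\delta}$. Altogether,
\[m^2\le2\Delta\kappa<2(k-1-m).\]
So $tt'\le(1+m)^2<2k-1$, which is \eqref{Product}.

Now complete $x$ to a triple $(w_0,w_1,x)$ as in Section~\ref{SubsecHourglass}. Moves on the first two terms give triples $(w_n,w_{n+1},x)$, $n\in\Z$, with $w_{n+1}+w_{n-1}=2kw_n$. Set
\[f_n=\frac{\det(w_n,x,y)}{\det(w_0,w_1,x)} .\]
The triple $(w_n,w_{n+1},x)$ is equivalent to some $(w_n,x,x')$, so $|f_n|=|B(x',y)|\ge1$. By \eqref{Traces}, the coordinate of $y$ along $x$ in the basis $(w_n,w_{n+1},x)$ is $t$, so that $y-tx=f_{n+1}w_n-f_nw_{n+1}$. Taking norms,
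\[tt'-1=2kf_nf_{n+1}-f_n^2-f_{n+1}^2=f_{n-1}f_{n+1}-f_n^2 .\]
Since $tt'\ge1$, all the $f_n$ have the same sign, say positive. Let $f\ge1$ be their infimum. From $f_{n-1}+f_{n+1}=2kf_n$ and $f_{n\pm1}\ge f$ we get $f_{n-1}f_{n+1}\ge f(2kf_n-f)$. Letting $f_n$ approach $f$, we find $tt'-1\ge(2k-2)f^2$. This contradicts \eqref{Product}.
\end{proof}

The smaller triple may be aligned. This case is dealt with by the next lemma. Call an hourglass \emph{minimal} if none of its triples has invariant in $(0,\Delta)$.

\begin{lemma}\label{Aligned}
Let $z$ be a minimal hourglass, and let $x\in\cP$ and $y\in\cQ$ satisfy $B(x,y)=0$. Then $z$ is equivalent to the double of a triple of invariant $\Delta$. Moreover, the half-turns about $x_1,x_2,x_3$ belong to $\langle R,s_x,s_y\rangle$.
\end{lemma}

\begin{proof}
The sextuple is equivalent to one of the form $(w_0,w_1,x,y,v_1,v_0)$, hence to $(w_0,w_1,y,x',v_1,v_0)$ with $x'=s_y(x)$. The first three points lie on a line $L_1$, and the product of their half-turns is the half-turn about a point $m\in L_1$. The last three have the same product, so they lie on a line $L_2$ through $m$. The points $x$ and $x'$ are equally far from $L_1$. Hence $L_1\ne L_2$, and if $\omega$ is their angle,
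\[\Delta=\sinh d(w_0,w_1)\,\sinh d(m,x')\,\sin\omega .\]

Apply Lemma~\ref{Euclid} on both lines, with origin $m$. The dense case cannot occur: two very close points on one line, with a fixed point of the other triple outside this line, would contradict minimality. So the coordinates of the points on $L_j$ generate a group $\Z t_j$ with $t_j>0$, and $z$ is equivalent to $(m_1,m_1,m,m,m_2,m_2)$, where $m_j\in L_j$ is at distance $t_j$ from $m$.

The invariant of $(m_1,m,m_2)$ is $\sinh t_1\sinh t_2\sin\omega$, which lies in $(0,\Delta]$. By minimality it equals $\Delta$, and so $d(w_0,w_1)=t_1$. As $d(y,w_0)\in\Z t_1$, the group generated by $s_y$ and $s_{w_0}s_{w_1}=Rs_x$ contains $s_{w_0}$ and $s_{w_1}$. The last assertion follows.
\end{proof}

\subsection{Proof of Proposition \ref{PropPoints}}

We use the classical fact that three half-turns generate a discrete group if their invariant is at least $1$, or is equal to $\cos(\pi/q)$ for an integer $q\ge3$; see \cite{Gil}. In the second case the three centres are the midpoints of the sides of a triangle with angle sum $2\pi/q$, and Poincar\'e's theorem applies.

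Since torsion is bounded, the invariants of the triples of $z$ take finitely many values in $(0,1)$. Suppose first that they take none. A non-aligned sextuple in a small disc contains a triple of small positive invariant, so $z$ is pinched by Theorem~\ref{ThmMW}(3). It is equivalent to the double of a non-aligned triple, whose invariant is at least $1$. Thus $\Lambda$ is discrete.

Otherwise $z$ is equivalent to a minimal hourglass. By Lemmas~\ref{Smaller} and~\ref{Aligned} it is pinched, and we may assume that it is a minimal hourglass of the form $(x_1,x_2,x_3,x_3,x_2,x_1)$. Then $\cP=\cQ$. Write $\phi=p\pi/q$ in lowest terms. If $p=1$, then $\Lambda$ is discrete, so suppose that $p\ge2$.

Let $x\in\cP$ be small. For $0<j<p$, the rotation of angle $\psi=2\pi j/q$ is a power of $R$, and it sends $x$ to a small point $y\in\cQ$. Since $0<\psi<2\phi$, formula \eqref{DefB} gives $B(x,y)<1$. By Lemma~\ref{Small} and minimality, $B(x,y)=0$, that is,
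\[\cosh^2u=\frac{\cos(\phi-\psi)}{\cos(\phi-\psi)-\cos\phi}.\]
So $\cos(\phi-2\pi j/q)$ does not depend on $j$, which forces $p=2$ or $p=3$. Taking $j=1$, we find respectively
\[\cosh u\,\sin\frac\pi q=\cos\frac\pi4\qquad\text{or}\qquad\cosh u\,\sin\frac\pi q=\cos\frac\pi3 .\]
By Lemma~\ref{Aligned}, $\Lambda=\langle R,s_x\rangle$. This group is generated by a rotation of angle $2\pi/q$ and a half-turn, whose centres are at distance $u$. The last formulas show that it is the triangle group $(2,4,q)$ or $(2,3,q)$. \qed

\section{Reduction of six lines}\label{SecLines}

\begin{proposition}\label{PropLines}
Let $z$ be a sextuple of $X_0^-$. If no pair of $z$ has an irrational rotation as its product, then $z$ is pinched and $\Lambda$ is discrete.
\end{proposition}

We fix such a sextuple. Since torsion is bounded, there is a finite set $F\subset(-1,1)$, made of cosines of rational multiples of $\pi$, such that every pair $(v,w)$ of $z$ satisfies $\langle v,w\rangle\in F$ or $|\langle v,w\rangle|\ge1$. As $\Lambda$ is non-elementary, it preserves no plane in $\R\times\C$.

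\subsection{Triples of lines}

\begin{lemma}\label{Obtuse}
Every triple of lines with $\Delta>0$ is equivalent to one with $k_1k_2k_3\le0$.
\end{lemma}

\begin{proof}
Suppose not. In each equivalent triple we can choose the signs of the vectors so that the three cosines are positive.

If one of them is $\cos\theta$ with $0<\theta<\frac\pi2$, replace the other two alternately. They run through consecutive terms of a sequence $r\cos(n\theta+\tau)$. This sequence is not always positive, a contradiction.

So we always have $1\le k_1\le k_2\le k_3$ after reordering. By \eqref{Gram}, $k_3$ is one of the numbers
\[k_1k_2\pm\sqrt{(k_1^2-1)(k_2^2-1)+\Delta^2}.\]
Writing $k_i=\cosh d_i$, the smaller one is less than $\cosh(d_2-d_1)\le k_2$. Hence $k_3$ is the larger one, and a move decreases it by at least $2\Delta$. This cannot go on indefinitely.
\end{proof}

\begin{lemma}\label{Gap}
There is $\varepsilon>0$ such that in every triple of $z$ with $0<\Delta<\varepsilon$, one vector is orthogonal to the other two.
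\end{lemma}

\begin{proof}
The conclusion is unaffected by moves, so we may assume that $k_1k_2k_3\le0$. Then $k_1^2+k_2^2+k_3^2\le1+\Delta^2$. If the three cosines lie in $F$, then $\Delta$ belongs to a finite set, which a small $\varepsilon$ excludes. Otherwise one of them has absolute value at least $1$, and the other two have absolute value at most $\Delta$. For small $\varepsilon$ these two lie in $F$ and must vanish.
\end{proof}

\subsection{Pinching}

The next proof uses peak reduction, in the way it is used for the Hurwitz action in Coxeter groups \cite{BDSW}, with hyperbolic distance in place of word length.

\begin{lemma}\label{Pinched}
The sextuple $z$ is pinched.
\end{lemma}

\begin{proof}
Fix $o\in\HH$. For a sextuple $(r_1,\dots,r_6)$, put $o_i=r_1\cdots r_i(o)$ and define its \emph{size} to be $\sum_i d(o,o_i)$. Among the conjugates of the sextuples equivalent to $z$, take a sequence $z_n$ whose sizes tend to the infimum. Since $d(o,r_io)=d(o_{i-1},o_i)$, we may assume that $z_n$ converges to some $z_\infty$. No move decreases the size of $z_\infty$.

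We claim that $z_\infty$ has a pair with two equal terms. If its size is zero, all its lines pass through $o$ and make angles in $\pi\Q$, so this follows from Lemma~\ref{Euclid}. Otherwise, let $i$ be the first index maximising $d(o,o_i)$. Let $t_j$ be the conjugate of $r_j$ by $r_1\cdots r_{j-1}$, a reflection exchanging $o_{j-1}$ and $o_j$. The move at positions $i,i+1$ and its inverse replace $o_i$ by $t_it_{i+1}o_i$ and $t_{i+1}t_io_i$, and keep the other $o_j$. So neither of these points is closer to $o$ than $o_i$ is. In particular $o_{i+1}\ne o_i$, since otherwise $t_it_{i+1}o_i=o_{i-1}$.

The lines of $t_i$ and $t_{i+1}$ therefore both meet $[o,o_i)$ transversally, the first at an interior point. Reflect the part of the segment beyond the farther intersection point in the corresponding line. Then reflect the part of the resulting path beyond the nearer one in the other line. We obtain a path of length $d(o,o_i)$ from $o$ to $t_it_{i+1}o_i$ or $t_{i+1}t_io_i$, and it has a corner unless $t_i=t_{i+1}$. Hence $r_i=r_{i+1}$, proving the claim.

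Applying the same moves to $z_\infty$ and to all the $z_n$, we may assume that the first two lines of $z_\infty$ coincide. Let $v_1,\dots,v_6$ be the vectors of $z_n$, for $n$ large. Each triple $(v_1,v_2,v_j)$ has invariant less than $\varepsilon$, and $\langle v_1,v_2\rangle\neq0$. If $v_1\ne\pm v_2$, Lemma~\ref{Gap} shows that each $v_j$ lies in the plane spanned by $v_1,v_2$ or is orthogonal to it. This plane would be invariant, which is impossible.

So $z$ is equivalent to a sextuple with $r_1=r_2$, and then $r_3r_4=r_6r_5$. If this isometry is trivial, we are done. If not, the last four lines belong to one pencil, and we apply Lemma~\ref{Euclid} to $(r_3,r_4,r_5)$. In the cyclic case, which always holds for concurrent lines, $z$ is pinched. In the dense case we get pairs $(r,r')$ in the pencil with $rr'\ne1$ tending to $1$. The invariant of $(r_1,r,r')$ tends to zero, and as before the plane of the pencil is invariant, a contradiction.
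\end{proof}

\subsection{Proof of Proposition \ref{PropLines}}

Consider the triples whose double is equivalent to $z$. They exist by Lemma~\ref{Pinched}. Each of them generates $\Lambda$, so has invariant at least $\varepsilon$ by Lemma~\ref{Gap}.

Suppose that the first two lines of such a triple $(r_1,r_2,r_3)$ meet at an angle $p\pi/q$, in lowest terms, with $1<p\le q/2$. By Lemma~\ref{Euclid}, $(r_1,r_1,r_2)$ is equivalent to $(r_1',r_1',r_2)$, where $r_1'$ meets $r_2$ at the same point with angle $\pi/q$. The double of $(r_1',r_2,r_3)$ is still equivalent to $z$, and the invariant has been multiplied by $\sin(\pi/q)/\sin(p\pi/q)$. These factors form a finite subset of $(0,1)$, so the operation can only be performed finitely many times, even when interspersed with leapfrog moves.

We thus reach a triple such that, in every equivalent triple, any two crossing lines make an angle of the form $\pi/q$. By Lemma~\ref{Obtuse} and a choice of signs, we may assume that the three cosines are non-positive. Each of them is then either $-\cos(\pi/q)$ for some $q$, or at most $-1$. The reflections in three independent vectors with such products generate a discrete Coxeter group \cite{Vin}. \qed

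\section{Dynamics}\label{SecDynamics}

\subsection{The strategy}

Let $\gamma$ be a simple closed curve. On the open subset of $X$ where $\gamma$ is elliptic, its angle $\theta_\gamma$ is an analytic function. By \cite{Gol}, a constant multiple of $\theta_\gamma$ is the Hamiltonian of the $2\pi$-periodic twist flow $\Phi^t_\gamma$, and the Dehn twist along $\gamma$ acts as $\Phi_\gamma^{\theta_\gamma}$. Where $\theta_\gamma/\pi$ is irrational, the orbits of the Dehn twist are equidistributed in those of the flow.

Let $E_\rho\subset T^*_{[\rho]}X$ be the span of the $d\theta_\gamma$, where $\gamma$ runs over the simple curves mapped to irrational rotations. Consider the invariant Borel set
\[\cI=\{[\rho]\in X\mid E_\rho=T^*_{[\rho]}X\}.\]
Generating the cotangent space in this way is the method of \cite{GX,MW1}. We need to do it at individual points.

\subsection{Generating the cotangent space}

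\begin{lemma}\label{Family}
Let $\gamma_n$, $n\in\Z$, be simple curves. Suppose that near $[\rho]$ the image of $\gamma_n$ is an element, or the square of an element, of half-trace
\[f_n=\alpha+\re(\beta e^{in\theta}),\]
where $\alpha,\theta$ are real and $\beta$ is complex, all three smooth. Suppose that at $[\rho]$ we have $|\alpha|<|\beta|$, $\theta\notin\pi\Q$ and $d\theta\in E_\rho$. Then some $\rho(\gamma_n)$ is an irrational rotation, and $E_\rho$ contains $d\alpha$, $d\re\beta$ and $d\im\beta$.
\end{lemma}

\begin{proof}
There are infinitely many $n$ with $|f_n|<1$, and each value is taken at most twice. As torsion is bounded, all but finitely many of them give irrational rotations. For these $df_n\in E_\rho$, hence $d\alpha+\re(e^{in\theta}d\beta)\in E_\rho$. Three distinct points of a circle are affinely independent, and the lemma follows.
\end{proof}

\begin{proposition}\label{Span}
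The class $[\rho]\in X$ belongs to $\cI$ in each of the following cases:
\begin{enumerate}
\item a non-separating simple curve is mapped to an irrational rotation;
\item $[\rho]\in X_0^+$ and the product of some triple is an irrational rotation.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $a$ be this curve, and let $b$ be a simple curve meeting $a$ once. Write the image of $a$ as $\operatorname{diag}(e^{i\theta},e^{-i\theta})$, and let $\beta$ be the upper left entry of the image of $b$, so that $|\beta|\ge1$. The simple curve $ba^n$ has half-trace $\re(\beta e^{in\theta})$. By Lemma~\ref{Family}, the differential of the trace of $b$ lies in $E_\rho$, and some $ba^n$ is mapped to an irrational rotation.

If $c$ is a non-separating curve disjoint from $a$, choose $b$ meeting each of $a$ and $c$ once. Then $c$ meets $ba^n$ once, and the same argument shows that the differential of the trace of $c$ lies in $E_\rho$.

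We may assume that $a=c_1c_2$. Each product $g_{i_1}\cdots g_{i_m}$ of Section~\ref{SubsecClosed} is an increasing product of two or four of the $c_j$. It is a non-separating simple curve, which meets $a$ once if it involves exactly one of $c_1,c_2$, and is disjoint from $a$ otherwise. The differentials of the traces of these products span the cotangent space.

(2) We may assume that the sextuple is an hourglass with $\phi\notin\pi\Q$, so $d\phi\in E_\rho$. We normalise nearby hourglasses as in Section~\ref{SubsecHourglass}.

Replacing the smallest cosine $k_1>1$ of a triple produces a cosine at least $2k_1-1$ times the largest one. By iterating, we make all three cosines as large as we like. Now $k(x_1)=\langle x_2,x_3\rangle$ and $k(x_3)=\langle x_1,x_2\rangle$. So, by \eqref{Traces}, we may assume that
\[\tanh u\tanh v>\cos\phi\quad\text{and}\quad u<v\]
for all $x\in\{x_1,x_3\}$ and $y\in\{y_1,y_3\}$. For such $x$ and $y$, the number
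\[\Delta\, B(x,R^ny)=\cosh u\cosh v\cos\phi-\sinh u\sinh v\cos(\psi-\phi+2n\phi)\]
is the half-trace of the product of a triple, and Lemma~\ref{Family} applies. It shows that $E_\rho$ contains $d\psi$ and the differentials of $\cosh u\cosh v$ and $\sinh u\sinh v$. It therefore contains those of $\cosh(u\pm v)$, hence $du$ and $dv$.

A tangent vector annihilated by $E_\rho$ thus fixes $R$, $x_1$, $x_3$, $y_1$ and $y_3$ to first order, up to a global rotation. It also fixes $s_{x_2}=s_{x_1}Rs_{x_3}$, and likewise $s_{y_2}$. So it is zero.
\end{proof}

\subsection{Orbits and measures}

\begin{proposition}\label{Rigid}
Let $C$ be one of the components $X_0^\pm$, $X_{\pm1}$. Every point of $\cI\cap C$ has a dense orbit in $C$. Every locally finite invariant measure $\mu$ on $C$ with $\mu(C\setminus\cI)=0$ is a multiple of $\nu|_C$.
\end{proposition}

\begin{proof}
Let $[\rho]\in\cI\cap C$, with orbit closure $Y$. Choose simple curves $\gamma_1,\dots,\gamma_6$, mapped to irrational rotations, whose angles $\theta_j$ are local coordinates. Let $\Phi_j$ be their flows, and for small times set
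\[\Psi_j(t_1,\dots,t_j)=\Phi_j^{t_j}\circ\dots\circ\Phi_1^{t_1}[\rho].\]
Suppose that $\Psi_{j-1}$ takes its values in $Y$. The analytic function $\theta_j\circ\Psi_{j-1}$ lies outside $\pi\Q$ at the origin, hence on a dense set, whether or not it is constant. The $\Phi_j$-orbits of the corresponding points lie in $Y$, so $\Psi_j$ takes its values in $Y$ by continuity. As $\Psi_6$ is a local diffeomorphism, $Y$ has non-empty interior. By Theorem~\ref{ThmMW}(1), $Y=C$.

We turn to $\mu$. Its restriction $\mu_\gamma$ to the set where $\gamma$ is an irrational rotation is invariant under $\Phi_\gamma$. Indeed, take a continuous function compactly supported in the domain of the flow. Its Birkhoff averages under the Dehn twist converge on this set to its average under the flow. They are uniformly bounded and supported in a fixed compact set, so dominated convergence applies.

Next, $\mu(Z)=0$ for every hypersurface $Z$. At each point of $Z\cap\cI$ there is a curve $\gamma$, mapped to an irrational rotation, whose flow is transverse to $Z$. If $\mu(Z)>0$, we can therefore find one curve $\gamma$ and a small compact piece $Z'$ of $Z$, transverse to $\Phi_\gamma$, with $\mu_\gamma(Z')>0$. For small $t$ the sets $\Phi^t_\gamma(Z')$ are disjoint and have the same $\mu_\gamma$-measure. This contradicts local finiteness.

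Near $[\rho]$, the set where $\theta_j\in\pi\Q$ is a countable union of hypersurfaces. So $\mu=\mu_{\gamma_j}$ there, and $\mu$ is locally invariant under the six flows $\Phi_j$. These preserve $\nu$ and their generators form a frame. Hence the density of $\mu$ with respect to $\nu$, taken as a distribution, is constant near $[\rho]$.

For each $c\ge0$, the set of points near which $\mu=c\nu$ is open and invariant. By ergodicity of $\nu$, at most one of these sets is non-empty, and it has full $\nu$-measure. It contains $\cI\cap C$, so it also has full $\mu$-measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmOrbits}]
If the image of $\rho$ is dense, Propositions~\ref{PropPoints} and~\ref{PropLines} give an irrational rotation of the kind required in Proposition~\ref{Span}. Thus (2) holds and $[\rho]\in\cI$, and (3) follows from Proposition~\ref{Rigid}.

If the image is discrete, then (2) fails, and the orbit is closed and discrete by Lemma~\ref{Closed}. By Propositions~\ref{PropPoints} and~\ref{PropLines} the sextuple is pinched. Up to a mapping class, $\rho$ then kills $c_1c_2$ and $c_3c_4$, which form a system of meridians of a handlebody.
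\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMeasures}]
The measures listed are locally finite and ergodic. Conversely, let $\mu$ be such a measure. If it is carried by $\cI$, apply Proposition~\ref{Rigid}. Otherwise it is carried by the representations with discrete image, whose orbits are closed. By ergodicity, almost every orbit is dense in the support of $\mu$. So this support is a single orbit.
\end{proof}

\section{A closed orbit with dense image}\label{SecExample}

\subsection{The representation}

Let $\zeta=e^{i\pi/4}$, and set
\[(h_1,\beta_1)=(\sqrt3,\sqrt2),\qquad(h_2,\beta_2)=(\sqrt6,2+i),\qquad(h_3,\beta_3)=(2,\sqrt3\,\zeta).\]
With the origin, these points are the vertices of a quadrilateral with angles $\frac\pi4,\frac\pi2,\frac\pi2,\frac\pi2$. We use their half-turns, and those of a copy rotated by $\frac\pi4$:
\[S_j=S(h_j,\beta_j),\qquad S_{j+3}=S(h_j,\zeta\beta_j)\qquad(j=1,2,3).\]
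The first row of $S_1S_2$ is $(-2\zeta,-\sqrt3)$, from which one finds
\[S_1S_2S_3=S_4S_5S_6=R,\qquad\text{where }R=\operatorname{diag}(\bar\zeta,\zeta).\]
Define
\[\rho(a_1)=S_1S_2,\quad\rho(b_1)=S_3S_2,\quad\rho(a_2)=S_4S_5,\quad\rho(b_2)=S_6S_5 .\]
Since $S_j^2=-1$, both commutators are equal to $-R^2$, and their product is $R^4=-1$. Thus $\rho$ is a representation in $\PSL$ which does not lift to $\SL$. Its Euler class is odd, hence equal to $\pm1$, and in particular $\rho$ is non-elementary. Its mirror image has the opposite Euler class.

\subsection{The image is dense}

The image is generated by the even words in $S_1,S_2,S_3$ and the even words in $S_4,S_5,S_6$. It is therefore normalised by $R$, and it contains $H=S_3S_4=(S_3R)(R^{-1}S_4)$ and $H'=RHR^{-1}$.

The diagonal entries of $H$ and $H'$ are equal to $h=\sqrt6-2\sqrt3$, and their off-diagonal entries differ by a factor $\pm i$. So $\tr HH'=2h^2$, and Fricke's identity gives
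\[\tr[H,H']=2-4(h^2-1)^2=2-4(17-12\sqrt2)^2 .\]
This number lies in $(-2,2)$, while its Galois conjugate does not. Hence $[H,H']$ is an irrational rotation, and the image is dense.

\subsection{Proof of Theorem \ref{ThmExample}}

The entries of the $S_j$ are algebraic integers of $\Q(i,\sqrt2,\sqrt3)$. Let $\sigma$ (resp.\ $\tau$) be the automorphism changing the sign of $\sqrt3$ (resp.\ $\sqrt2$) and fixing the other two generators. Put $J=R^2$, so that $JS(h,\beta)J^{-1}=S(h,-\beta)=-S(-h,\beta)$. By inspection,
\[\sigma(S_j)=\pm JS_jJ^{-1}\ \text{ for all }j,\qquad
\tau(S_j)=\begin{cases}\pm JS_jJ^{-1}&\text{if }j\le3,\\ \pm S_j&\text{if }j\ge4.\end{cases}\]
The first formula shows that the real algebraic integer $\tr^2\rho(\gamma)$ is fixed by $\sigma$, so it belongs to $\Z[\sqrt2]$.

Represent $\iota$ by conjugation by $c_1c_2c_3=(c_4c_5c_6)^{-1}$. The subgroups $\langle c_1,c_2,c_3\rangle$ and $\langle c_4,c_5,c_6\rangle$ are free products of three groups of order two, and on each of them separately $c_j\mapsto S_j$ extends $\rho$. Hence $\rho\circ\iota$ equals $R\rho R^{-1}$ on $\langle a_1,b_1\rangle$ and $R^{-1}\rho R$ on $\langle a_2,b_2\rangle$. After conjugating by $R$, we recognise $\tau\circ\rho$. Therefore
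\begin{equation}\label{Galois}
\tr^2\rho(\gamma)\in\Z[\sqrt2]\quad\text{and}\quad\tr^2\rho(\iota\gamma)=\tau\bigl(\tr^2\rho(\gamma)\bigr)\qquad\text{for all }\gamma\in\Gamma .
\end{equation}

As $\iota$ is central in $\mcg(\Sigma)$, every representation $\rho'$ in the orbit of $\rho$ also satisfies \eqref{Galois}. So the pair $(\tr^2\rho'(\gamma),\tr^2\rho'(\iota\gamma))$ belongs to the lattice $\{(x,\tau x)\mid x\in\Z[\sqrt2]\}$ of $\R^2$. Along a convergent sequence it is eventually constant, and by Lemma~\ref{Closed} the orbit is closed and discrete.

Finally, $\iota$ commutes with all Dehn twists, so it preserves every unoriented simple closed curve $\gamma$ up to isotopy. For such a curve, \eqref{Galois} gives $\tr^2\rho(\gamma)\in\Z$. \qed

\end{document}
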